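\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cU{{\mathcal U}}
\def\chat{{\widehat c}}
\def\id{{\rm id}}
\def\Int{{\rm Int}\,}
\def\phihat{{\widehat \phi}}
\def\wH{{\widehat H}}

\numberwithin{equation}{section}

\title[The sharp contact energy-capacity inequality]{The sharp contact energy-capacity inequality: symplectization and the shortest contractible Reeb orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an energy-capacity inequality with the optimal constant, and with no conformal factor, on every closed contact manifold.
It bounds the energy of a displacing contact isotopy from below by the smaller of two numbers, a Gromov width measured in the symplectization and the shortest period of a contractible Reeb orbit.
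The period may be omitted for strongly fillable and for hypertight contact structures, and for all sufficiently small sets.
This determines the displacement energy of small Darboux boxes exactly.
The period cannot be omitted for any overtwisted contact structure, and examples with arbitrarily large displaced sets show that its contribution is optimal up to a factor depending only on the dimension.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}
A Hamiltonian diffeomorphism $\phi$ of a closed symplectic manifold that moves a compact set $A$ off itself satisfies
\begin{align} \label{eqn:symplectic}
	c (A) \le E (\phi),
\end{align}
where $c$ is the Gromov width and $E$ the Hofer norm.
This optimal form of the energy-capacity inequality is due to M.~Usher \cite{usher}.
With a factor $\frac12$ on the left it goes back to F.~Lalonde and D.~McDuff \cite{lm}, who state it for arbitrary symplectic manifolds.

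A contact analog was introduced by S.~M\"uller and P.~Spaeth \cite[Theorem~1.1]{ms}.
Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1 \ge 3$ with a contact form $\alpha$, and let $W = M \times \R$ be its symplectization.
If the time-one map of a contact Hamiltonian $H$ displaces a compact set $K \subset M$, their estimate reads
\begin{align} \label{eqn:ms}
	\frac{c (K \times [a,b])}{2 e^{b+1}} \, e^{-|h|} \le \| H \|_\alpha .
\end{align}
Here $h$ is the conformal factor of the isotopy, and $\| H \|_\alpha$ is the time integral of the oscillation plus the absolute mean value of $H_t$.
E.~Shelukhin \cite[Proposition~11 and Corollary~15]{sh17} eliminated $h$, and arrived at
\begin{align} \label{eqn:shelukhin}
	\tfrac14 \, \chat_\alpha (K) \le | H |_\alpha,
\end{align}
where $\chat_\alpha (K) = c (K \times (-\infty,0])$ and $| H |_\alpha = \int_0^1 \max |H_t| \, dt$.
Both estimates are deduced from the inequality of \cite{lm} in the non-compact manifold $W$.

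The aim of this paper is to find the optimal inequality.
We measure energy by
	\[ E_\alpha (H) = \int_0^1 \left( \max_M H_t^+ + \max_M H_t^- \right) dt, \quad H_t^\pm = \max (\pm H_t, 0), \]
which is at most $\| H \|_\alpha$ and at most $2 | H |_\alpha$.
The statement one hopes for is
\begin{align} \label{eqn:sharp}
	\chat_\alpha (K) \le E_\alpha (H),
\end{align}
which improves both (\ref{eqn:ms}) and (\ref{eqn:shelukhin}) by at least a factor of two.
We show that the constant $1$ is indeed correct, up to a threshold that is set by Reeb dynamics.
For a contact form $\gamma$, let $\rho (\gamma) \in (0,\infty]$ be the shortest period of a contractible closed Reeb orbit, and let $W_\gamma \subset W$ be the closed region below the graph of $\gamma$.

\begin{thm}[Sharp contact energy-capacity inequality] \label{thm:main}
Let $\gamma \le \alpha$ be contact forms on a closed contact manifold $(M,\xi)$.
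If the lift of $\phi_H^1$ to the symplectization displaces a compact set $A \subset W_\alpha \setminus W_\gamma$, then
	\[ \min \{ c (A), \rho (\gamma) \} \le E_\alpha (H). \]
In particular, if $\phi_H^1$ displaces a compact set $K \subset M$, then for all $a < b$,
\begin{align} \label{eqn:main}
	e^{-b} \min \{ c (K \times [a,b]), e^a \rho (\alpha) \} \le E_\alpha (H) \le \| H \|_\alpha .
\end{align}
\end{thm}

The proof occupies Sections~\ref{sec:weighted} and \ref{sec:inequality}.
Recall that $\xi$ is \emph{hypertight} if $\rho (\gamma) = \infty$ for some contact form $\gamma$.
Write $B^{2m} (s) = \{ \pi |w|^2 \le s \} \subset \C^m$, and let $\alpha_0$ be the standard contact form on $\C^{n-1} \times \R$.
A \emph{box of size $s$} in $(M,\alpha)$ is the image of $B^{2n-2} (s) \times [0,s]$ under an embedding $\iota \colon B^{2n-2} (s) \times [0,2s] \to M$ with $\iota^* \alpha = \alpha_0$.

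\begin{thm}[Displacement of subsets of $M$] \label{thm:subsets}
Let $\alpha$ be any contact form on a closed contact manifold $(M,\xi)$, and suppose $\phi_H^1$ displaces a compact set $K \subset M$.
\begin{enumerate}
	\item [(i)] If $\xi$ is strongly fillable or hypertight, then $\chat_\alpha (K) \le E_\alpha (H)$.
	\item [(ii)] If $K$ is contained in a box, then $\min \{ \chat_\alpha (K), \rho (\alpha) \} \le E_\alpha (H)$.
\end{enumerate}
Moreover, for every $(M,\alpha)$, inequality~(\ref{eqn:sharp}) holds for all $K$ of sufficiently small diameter.
\end{thm}

The constant in front of the capacity is optimal on every closed contact manifold.

\begin{cor}[Displacement energy of a box] \label{cor:box}
Let $Q$ be a box of size $s \le \rho (\alpha)$.
Then $\chat_\alpha (Q) = s$, and the infima of $E_\alpha (H)$ and of $\| H \|_\alpha$ over all $H$ whose time-one map displaces $Q$ are both equal to $s$.
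If $Q = B^{2n-2} (s) \times [0,s]$ in a fixed Darboux chart of $\alpha$ centered at the origin, and $s$ is sufficiently small, then the infimum of $| H |_\alpha$ equals $s/2$.
\end{cor}

See Section~\ref{sec:boxes} for the proof.
Our last theorem shows that inequality~(\ref{eqn:sharp}) is false in general, and that the threshold $\rho$ has the right order of magnitude.

\begin{thm}[Necessity of the threshold] \label{thm:threshold}
For each $n \ge 2$ there is a constant $C_n$ such that the following holds for all $s > 0$.
\begin{enumerate}
	\item [(i)] Some closed $(M^{2n-1},\alpha)$ with $\rho (\alpha) \ge 1$ contains a box of size $s$ that is displaced by a Hamiltonian with $| H |_\alpha \le C_n$.
	\item [(ii)] Every closed overtwisted $(M^{2n-1},\xi)$ has a contact form $\alpha$ with a box of size $s$ that is displaced by a Hamiltonian with $| H |_\alpha \le C_n$.
\end{enumerate}
\end{thm}

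Theorem~\ref{thm:threshold} conflicts with published statements.
It shows that (\ref{eqn:shelukhin}) does not hold on all closed contact manifolds, even with a smaller constant.
The reason is that the inequality of \cite{lm} fails in the symplectization of an overtwisted contact manifold, see Section~\ref{sec:examples}.
We therefore never use that inequality on a non-compact manifold.
The qualitative conclusions of \cite[Theorem~1.1]{ms} and the non-degeneracy of Shelukhin's norm remain true on all closed contact manifolds, since they follow from (\ref{eqn:main}).

The closest earlier results on the rigid side concern Legendrian and Lagrangian submanifolds.
G.~Dimitroglou Rizell and M.~Sullivan \cite{drs} proved that Reeb chords between a Legendrian and its image persist up to a threshold given by short chords and contractible orbits, and their theorem is our main analytic input.
Shelukhin \cite{sh26} recently obtained sharp displacement bounds for rational Lagrangians in the symplectizations of hypertight, Liouville fillable and certain other contact manifolds.
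He also points out that these bounds fail in overtwisted examples.
The idea of detecting the full Gromov width of a ball through the characteristic foliation of its boundary appears in the work of J.~Swoboda and F.~Ziltener \cite{sz}.
On the flexible side, \'A.~del Pino and L.~Nakamura \cite{dpn} bound the energy of Legendrian isotopies by the size of an overtwisted disk, and relate that size to Reeb periods by means of \cite{drs}.
Theorem~\ref{thm:threshold} is a counterpart for sets with interior, and is proved by a different method.

Section~\ref{sec:review} fixes conventions, and Section~\ref{sec:tools} states the results that we quote.
The main step is taken in Section~\ref{sec:weighted}.
There we turn a ball in $W$ into a closed Legendrian in a closed contact manifold of higher dimension, whose Reeb flow we can control.
Section~\ref{sec:inequality} deduces Theorem~\ref{thm:main} and Theorem~\ref{thm:subsets}~(i), and Section~\ref{sec:boxes} treats boxes.
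The examples for Theorem~\ref{thm:threshold} are constructed in Section~\ref{sec:examples}, independently of the lower bounds.
Section~\ref{sec:questions} records what we leave open.

\section{Review of contact dynamics and symplectization} \label{sec:review}
Throughout, $(M,\xi)$ is closed, connected and cooriented, and contact forms are positive with respect to the coorientation.
The Reeb vector field of $\alpha$ is denoted by $R_\alpha$.
A contact isotopy $\{ \phi_H^t \}$ with generating vector fields $X_t$ has the Hamiltonian $H_t = \alpha (X_t)$, and its conformal factor is defined by $(\phi_H^t)^* \alpha = e^{h_t} \alpha$.
If $k$ is a positive function, then the same isotopy has the Hamiltonian $H_t / k$ with respect to $\alpha / k$, and $R_{\alpha / k}$ is the contact vector field whose Hamiltonian with respect to $\alpha$ is $k$.
Multiply covered orbits are included in the definition of $\rho$, and $\rho (s \alpha) = s \rho (\alpha)$ for constants $s > 0$.

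On an exact symplectic manifold with primitive $\lambda$, we define Hamiltonian vector fields by $\iota (X_F) d\lambda = - dF$.
If a function $F$ on this manifold is regarded as a contact Hamiltonian on its product with a line or circle, with the contact form $dq + \lambda$, then its contact vector field is
\begin{align} \label{eqn:contactization}
	X_F + (F - \lambda (X_F)) \, \partial_q .
\end{align}
On $\C^m$ we use $\lambda_0 = \frac12 \sum (x_j dy_j - y_j dx_j)$, and we put $\alpha_0 = dz + \lambda_0$.
The function $I = \pi |w|^2$ generates the flow $w \mapsto e^{2 \pi i t} w$, and $\lambda_0 (X_I) = I$.

The symplectization $W = M \times \R$ carries the primitive $\lambda = e^\theta \alpha$.
The isotopy $\phi_H^t$ lifts to $\phihat_H^t (x,\theta) = (\phi_H^t (x), \theta - h_t (x))$, which is generated by $\wH_t = e^\theta H_t$.
The opposite sign of the symplectic form is used in \cite{ms}, which affects neither these lifts nor Gromov widths.
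Each contact form $\gamma$ determines a function $r_\gamma \colon W \to (0,\infty)$ by $\lambda = r_\gamma \gamma$, and
	\[ W_\gamma = \{ r_\gamma \le 1 \}. \]
In the coordinates $(x,r_\gamma)$, the Hamiltonian vector field of $r_\gamma$ is $R_\gamma$, and $\wH_t = r_\gamma \cdot \gamma (X_t)$.
In particular, $\sup_{W_\alpha} \wH_t^\pm = \max_M H_t^\pm$.

A \emph{ball of capacity $u$} in $W$ is the image of $B^{2n} (u)$ under a symplectic embedding of a neighborhood of $B^{2n} (u)$.
The Gromov width $c (A)$ is the supremum of the capacities of balls in $\Int A$.
Finally, the norm of \cite{ms} is
	\[ \| H \|_\alpha = \int_0^1 \left( \max H_t - \min H_t + | m_t | \right) dt, \]
where $m_t$ is the mean value of $H_t$ with respect to $\alpha \wedge (d\alpha)^{n-1}$.
Since $m_t$ lies between $\min H_t$ and $\max H_t$, we have $E_\alpha (H) \le \| H \|_\alpha \le 3 | H |_\alpha$.

\section{Review of rigidity and flexibility} \label{sec:tools}
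We quote the following results.

\begin{thm}[Persistence of Reeb chords {\cite[Theorem~1.1]{drs}}] \label{thm:drs}
Let $\beta$ be a non-degenerate contact form on a closed manifold $Y$, and $\Lambda \subset Y$ a generic closed Legendrian.
Let $l > 0$ be smaller than $\rho (\beta)$ and than the length of every Reeb chord of $\Lambda$.
If the Hamiltonian $G$ of a contact isotopy $\{ \psi^t \}$ satisfies
	\[ \int_0^1 (\max G_t - \min G_t) \, dt < l, \]
then some Reeb trajectory meets both $\Lambda$ and $\psi^1 (\Lambda)$.
\end{thm}

This is the case $k = 1$ of the cited theorem, with $\Z_2$-coefficients.
The constant $\hbar$ there is at least $\rho (\beta)$.
The augmentation hypothesis is automatic, because the algebra generated by the chords shorter than $l$ is the ground field.

\begin{thm}[Fillable case] \label{thm:fillable}
\begin{enumerate}
	\item [(a)] If the time-one map of a Hamiltonian $F$ on a closed symplectic manifold displaces a ball of capacity $u$, then $\int_0^1 (\max F_t - \min F_t) \, dt \ge u$ \cite[Theorem~1.1]{usher}.
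	\item [(b)] Every strong symplectic filling embeds into a closed symplectic manifold of the same dimension \cite[Corollary~1.9]{ce}, see also \cite{lazarev}.
\end{enumerate}
\end{thm}

An \emph{almost contact structure} on a manifold of dimension $2m+1$ is a cooriented hyperplane field with a conformal class of non-degenerate two-forms on it.
It can be represented by a one-form $\beta$ and a two-form $\Omega$ with $\beta \wedge \Omega^m \neq 0$.
The next theorem is due to M.~S.~Borman, Y.~Eliashberg and E.~Murphy, and extends Eliashberg's classification in dimension three \cite{eliashberg}.

\begin{thm}[$h$-principle {\cite[Theorems~1.1, 1.2 and Corollary~1.4]{bem}}] \label{thm:bem}
Let $Y$ be a closed connected manifold, and $A \subset Y$ a closed subset.
\begin{enumerate}
	\item [(a)] An almost contact structure that is contact near $A$ is homotopic, relative to a neighborhood of $A$, to a contact structure.
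	\item [(b)] Suppose $Y \setminus A$ is connected, and fix a germ of a contact structure along $A \cup \Delta$, where $\Delta \subset Y \setminus A$ is an overtwisted disk of this germ.
	The inclusion of the space of contact structures with this germ into the space of almost contact structures with this germ is a weak homotopy equivalence.
	\item [(c)] An open ball with any contact structure admits a contact embedding into any overtwisted contact manifold of the same dimension.
\end{enumerate}
\end{thm}

\section{A weighted energy-capacity inequality in the symplectization} \label{sec:weighted}
In this section we consider compactly supported Hamiltonians on $W$.
Their supports may reach arbitrarily far into the negative end, provided the Hamiltonians decay linearly there.

\begin{pro} \label{pro:weighted}
Let $\gamma$ be a contact form, $r = r_\gamma$, and $B \subset \{ r > 1 \}$ a ball of capacity $u$.
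Suppose $F \colon [0,1] \times W \to \R$ is compactly supported, $\phi_F^1$ displaces $B$, and
	\[ - e_- (t) \min (1,r) \le F_t \le e_+ (t) \min (1,r) \]
for continuous functions $e_\pm \ge 0$.
Then $\int_0^1 (e_+ + e_-) \, dt \ge \min \{ u, \rho (\gamma) \}$.
\end{pro}

\begin{proof}
Suppose not.
Choose $u_0 < u$, $l$ and $\epsilon > 0$ with
\begin{align} \label{eqn:choices}
	\int_0^1 (e_+ + e_-) \, dt < l, \quad (1 + \epsilon) \, l < \min \{ u_0, \rho (\gamma) \},
\end{align}
and then $m$ so large that $u_0 / u + u_0 / m < 1$.
Identify $W$ with $M \times (0,\infty)$, so that $\lambda = r \gamma$.
Choose $0 < r_0 < 1 < r_1$ such that $B$ and the supports of all $F_t$ lie in $M \times (r_0,r_1)$.
There is a compactly supported smooth function $\kappa \colon (0,\infty) \to [0,1]$ with
	\[ \kappa (r) \ge \min (1,r) \ \text{on } [r_0,r_1], \quad \text{and} \quad | \kappa' | \le 1 + \epsilon . \]
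Indeed, let $\kappa$ rise with slope $1 + \epsilon$ from a point very close to $0$ until it reaches the value $1$, keep it constant until past $r_1$, let it decrease slowly to $0$, and smooth the corners.
Note that $\kappa = 1$ on $[1,r_1]$.
Let $\mu \colon [0,\infty) \to [0,1]$ be a non-increasing smooth function with compact support that equals $1$ on $[0,m+2]$.

\smallskip \noindent
\emph{Step 1: a closed contact manifold.}
Put $S^1 = \R / u_0 \Z$, with coordinate $q$, and consider
	\[ D = M \times J \times B^{2n} (L) \times S^1, \quad \beta_0 = dq + r \gamma + \lambda_0 . \]
Here $J \subset (0,\infty)$ is a compact interval that contains the support of $\kappa$ in its interior, and $\mu$ vanishes near $[L,\infty)$.
The coordinate on $B^{2n} (L)$ is $w$, and $I = \pi |w|^2$.

Embed $J$ into a long circle $C$ with coordinate $y$, and extend the function $r = y$ from a neighborhood of $J$ to a positive function on $C$.
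Embed $B^{2n} (L)$ into a large flat torus $(T^{2n},\omega_0)$.
The two-form $\Omega = dy \wedge \gamma + r (y) \, d\gamma + \omega_0$ on $M \times C \times T^{2n}$ is non-degenerate.
If $\sigma$ is any one-form on this manifold that extends $r \gamma + \lambda_0$, then $(dq + \sigma, \Omega)$ is an almost contact structure on
	\[ Y = M \times C \times T^{2n} \times S^1 \]
that agrees with $(\beta_0, d\beta_0)$ near $D$.
By Theorem~\ref{thm:bem}~(a), $\beta_0$ extends to a contact form on $Y$, which we again call $\beta_0$.

\smallskip \noindent
\emph{Step 2: a contact form without short contractible orbits.}
Choose $0 < \delta < \epsilon$ with $\rho (\beta_0) / \delta > l$.
Define $k = \delta + \kappa (r) \mu (I)$ on $D$ and $k = \delta$ elsewhere, and put $\beta_1 = \beta_0 / k$.
We claim that
\begin{align} \label{eqn:orbits}
	\rho (\beta_1) > l .
\end{align}
By (\ref{eqn:contactization}), on $D$ we have
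	\[ R_{\beta_1} = \kappa' \mu \, R_\gamma + \kappa \mu' X_I + (k - r \kappa' \mu - I \kappa \mu') \, \partial_q . \]
The functions $r$ and $I$ are constant along this flow, hence so are the three coefficients, and $D$ is invariant.
Outside $D$ we have $R_{\beta_1} = \delta R_{\beta_0}$, so contractible orbits there have period at least $\rho (\beta_0) / \delta > l$.

Consider a closed orbit in $D$ of period $T$ that is contractible in $Y$.
If $\kappa' \mu = 0$ along it, then the coefficient of $\partial_q$ is at least $k > 0$, and the projection of the orbit to $S^1$ is not contractible.
Thus $\kappa' \mu \neq 0$.
Up to orientation, the projection to $M$ is then a contractible closed Reeb orbit of $\gamma$ of period $| \kappa' \mu | \, T$.
Therefore $T \ge \rho (\gamma) / (1 + \epsilon) > l$, which proves (\ref{eqn:orbits}).

\smallskip \noindent
\emph{Step 3: a Legendrian without short chords.}
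Let $v \in \C^n$ be the symplectic coordinate near $B$.
There $r \gamma - \lambda_0 (v)$ is exact, so after adding a function of $v$ to $q$, we have $\beta_0 = dq + \lambda_0 (v) + \lambda_0 (w)$.
In these coordinates define
	\[ P = \frac{\pi |v|^2}{u} + \frac{\pi |w|^2}{m}, \quad \cU = \{ P < 1 \} \times S^1 \subset Y . \]
Near the closure of $\cU$ we have $k = 1 + \delta$ and $R_{\beta_1} = (1 + \delta) \partial_q$.
In particular, $\cU$ is invariant under the Reeb flow.
Let
	\[ \Lambda = \left\{ (v, e^{2 \pi i \tau} \bar v, - u_0 \tau) \mid \pi |v|^2 = u_0, \ \tau \in \R / \Z \right\} \subset \cU . \]
The form $\lambda_0 (w)$ pulls back to $- \lambda_0 (v) + u_0 \, d\tau$, so $\beta_0$ vanishes on $\Lambda$.
Since $\dim \Lambda = 2n$ and $\dim Y = 4n + 1$, it is a closed Legendrian.
The coordinates $(v,w)$ of a point of $\Lambda$ determine $\tau$.
Thus every Reeb chord of $\Lambda$ goes around the circle $S^1$ an integer number of times, and its length is at least $u_0 / (1 + \delta) > l$.

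\smallskip \noindent
\emph{Step 4: the isotopy.}
Let $\nu \colon [0,\infty) \to [0,1]$ be smooth, equal to $1$ on $[0,m+1]$, and supported in $[0,m+2]$.
Extend $\nu (I) F_t$ by zero to $Y$, and let $\psi^t$ be the isotopy that it generates with respect to $\beta_0$.
By (\ref{eqn:contactization}), on the part of $D$ where $I \le m$ this isotopy covers $\phi_F^t \times \id$.
As $\cU$ lies over $B$, we obtain
\begin{align} \label{eqn:displaced}
	\psi^1 (\cU) \cap \cU = \emptyset .
\end{align}
The Hamiltonian of $\psi^t$ with respect to $\beta_1$ is $G_t = \nu (I) F_t / k$.
On its support, $k \ge \min (1,r)$.
Hence $- e_- (t) \le G_t \le e_+ (t)$, and by (\ref{eqn:choices}) the integral of the oscillation of $G_t$ is less than $l$.

\smallskip \noindent
\emph{Step 5: genericity.}
The strict bounds in Steps 2, 3 and 4 persist under $C^\infty$-small perturbations of $\beta_1$ and $\Lambda$.
For the periods and chord lengths this follows from the Arzel\`a--Ascoli theorem, because the Reeb field vanishes nowhere and is nowhere tangent to $\Lambda$.
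We show that $\beta_1$ can be approximated by non-degenerate forms whose Reeb flows still preserve $\cU$.

Let $\Sigma = \partial \cU$.
Add to $k$ a small multiple $\eta$ of a function that equals $P$ near $\Sigma$, and call the resulting contact form $\beta_2$.
By (\ref{eqn:contactization}), its Reeb flow preserves $\Sigma$, and is given there by
	\[ (v,w,q) \mapsto \left( e^{2 \pi i \eta t / u} v, e^{2 \pi i \eta t / m} w, q + (1 + \delta) t \right) . \]
For all but countably many $\eta$, this flow has no closed orbit on $\Sigma$.
Fix such an $\eta$.
The forms $e^g \beta_2$, with $g$ vanishing to infinite order along $\Sigma$, make up a Baire space $\mathcal B$, and all have the same Reeb field along $\Sigma$.

For $T > 0$, the forms whose closed orbits of period at most $T$ are non-degenerate form an open subset of $\mathcal B$.
This subset is also dense.
Indeed, given $\beta \in \mathcal B$, compactness yields a neighborhood $V$ of $\Sigma$ that meets no closed orbit of period at most $T$ of any form close to $\beta$.
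Take a non-degenerate form $\beta'$ for the same contact structure that is very close to $\beta$, and use a fixed cut-off function to interpolate between $\beta$ near $\Sigma$ and $\beta'$ outside $V$.
The closed orbits of period at most $T$ of the result are orbits of $\beta'$, and so are non-degenerate.

By Baire's theorem there is a non-degenerate $\beta \in \mathcal B$ arbitrarily close to $\beta_2$.
Its Reeb flow preserves $\Sigma$, and hence $\cU$.
Replace $\Lambda$ by a nearby generic Legendrian in $\cU$.
Theorem~\ref{thm:drs} provides a Reeb trajectory that meets $\Lambda \subset \cU$ and $\psi^1 (\Lambda) \subset \psi^1 (\cU)$.
This trajectory stays in $\cU$, contradicting (\ref{eqn:displaced}).
\end{proof}

\section{The contact energy-capacity inequality} \label{sec:inequality}
To apply Proposition~\ref{pro:weighted}, we must replace $\wH$ by a bounded Hamiltonian.
The following lemma is a variant of the trick of Usher that is used in \cite{sh17} to remove the conformal factor.
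This variant also retains the linear decay at the negative end.

\begin{lem} \label{lem:cutoff}
Let $\gamma$ be a contact form, $A \subset W$ a compact set displaced by $\phihat_H^1$, and $B \subset \Int A$ a ball.
Define $e_\pm (t) = \sup_{A \cup W_\gamma} \wH_t^\pm$.
For every $\epsilon > 0$ there is a compactly supported Hamiltonian $F$ on $W$ such that $\phi_F^1$ displaces $B$, and
	\[ \pm F_t \le (1 + \epsilon) \, e_\pm (t) \min (1, r_\gamma) . \]
\end{lem}

\begin{proof}
Let $\nu \colon W \to [0,1]$ be compactly supported and equal to $1$ near $\bigcup_t \phihat_H^t (B)$.
Then the time-one map of $G = \nu \wH$ displaces $B$.
Let $\chi \colon W \to [0,1]$ equal $1$ near $B \cup W_\gamma$, with support in $\Int A \cup \{ r_\gamma < 1 + \epsilon \}$.
The flow $\psi^t$ of $(1 - \chi) G$ fixes $B \cup W_\gamma$ pointwise.
The isotopy $(\psi^t)^{-1} \circ \phi_G^t$ is generated by
	\[ F_t = (\chi G_t) \circ \psi^t , \]
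and its time-one map sends $B$ to a set that is disjoint from $(\psi^1)^{-1} (B) = B$.
Since $\wH_t$ is linear in $r_\gamma$, we have $\pm \chi G_t \le (1 + \epsilon) e_\pm (t)$ everywhere, and thus the same bound for $\pm F_t$.
On $W_\gamma$ we have $F_t = \nu \wH_t$, and so $\pm F_t \le r_\gamma \, e_\pm (t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B \subset \Int A$ be a ball of capacity $u$.
Since $A \cup W_\gamma \subset W_\alpha$, the functions in Lemma~\ref{lem:cutoff} satisfy $e_\pm (t) \le \max_M H_t^\pm$.
The lemma and Proposition~\ref{pro:weighted} give
	\[ \min \{ u, \rho (\gamma) \} \le (1 + \epsilon) E_\alpha (H) . \]
Let $\epsilon \to 0$ and $u \to c (A)$.
To obtain (\ref{eqn:main}), apply this to $A = K \times [a,b]$ and the forms $e^{a'} \alpha \le e^b \alpha$, where $a' < a$.
The energy of the isotopy with respect to $e^b \alpha$ is $e^b E_\alpha (H)$, and we let $a' \to a$.
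\end{proof}

The argument only involves the values of $\wH$ on $A \cup W_\gamma$.
Thus Theorem~\ref{thm:main} remains true with $E_\alpha (H)$ replaced by the integral of $e_+ + e_-$.

\begin{proof}[Proof of Theorem~\ref{thm:subsets}~(i)]
Let $A \subset K \times (-\infty,0)$ be a ball of capacity $u$.
It suffices to show that $u \le E_\alpha (H)$.

If $\rho (\gamma_0) = \infty$, choose $s > 0$ so small that $\gamma = s \gamma_0$ satisfies $\gamma \le \alpha$ and $A \cap W_\gamma = \emptyset$, and apply Theorem~\ref{thm:main}.

The strongly fillable case is a direct combination of known results.
Lemma~\ref{lem:cutoff} with $\gamma = \alpha$ gives a compactly supported Hamiltonian $F$ of Hofer length at most $(1 + \epsilon) E_\alpha (H)$ that displaces a ball of capacity $u - \epsilon$.
If we multiply the symplectic form of a strong filling by a small constant, and attach a long piece of the symplectization, we obtain a strong filling that contains any prescribed compact subset of $W$.
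By Theorem~\ref{thm:fillable}~(b), we may therefore regard $F$ as a Hamiltonian on a closed symplectic manifold.
Theorem~\ref{thm:fillable}~(a) gives $u - \epsilon \le (1 + \epsilon) E_\alpha (H)$.
\end{proof}

\section{The displacement energy of a box} \label{sec:boxes}
We first compute the capacity.

\begin{lem} \label{lem:capacity}
A box $Q$ of size $s$ has $\chat_\alpha (Q) = s$.
\end{lem}

\begin{proof}
The map $(w,z,\theta) \mapsto (w',r,z) = (e^{\theta / 2} w, e^\theta, z)$ identifies $\Int Q \times (-\infty,0)$ with
	\[ \{ \pi |w'|^2 < s r, \ 0 < r < 1, \ 0 < z < s \}, \]
and pulls back $\lambda_0 (w') + r \, dz$ to $e^\theta \alpha_0$.
The $(r,z)$-rectangle has area $s$, so $\chat_\alpha (Q) \le s$ by Gromov's non-squeezing theorem \cite{gromov}.

For $u < s$, there is an area preserving embedding $\zeta \mapsto (r (\zeta), z (\zeta))$ of $B^2 (u)$ into this rectangle with $s (1 - r (\zeta)) < \pi |\zeta|^2 + s - u$.
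It is obtained in the usual way, by sending concentric circles to nested, nearly rectangular curves \cite[Section~3.1]{schlenk}.
If $(w',\zeta) \in B^{2n} (u)$, then $\pi |w'|^2 \le u - \pi |\zeta|^2 < s r (\zeta)$.
Thus the product of this map with the identity embeds $B^{2n} (u)$ into the set above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subsets}~(ii)]
Let $K$ lie in a box $Q$ of size $s$, and let $A \subset \Int K \times (-\infty,0)$ be a ball of capacity $u$.
By Lemma~\ref{lem:capacity}, $u \le s$.
In the coordinates of the box, put
	\[ g = 1 + g_1 (z) \, g_2 (I), \]
where $g_1 \ge 0$ is supported in $(0,s)$, and $g_2 \ge 0$ is non-increasing and supported in $[0,s)$.
Extend $g$ by $1$ to $M$.
The projection of $A$ is a compact subset of $\Int Q$, so we can choose $g_1$ and $g_2$ with $g e^\theta > 1$ on $A$.
Then $\gamma = \alpha / g$ satisfies $\gamma \le \alpha$ and $A \subset W_\alpha \setminus W_\gamma$.

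In $Q$ we have $dz (R_\gamma) = g - I \, \partial g / \partial I \ge 1$, and $R_\gamma = \partial_z$ near $\partial Q$.
An orbit of $R_\gamma$ that meets $\Int Q$ therefore leaves $Q$ through the face $z = s$.
It then spends the time $s$ crossing $B^{2n-2} (s) \times [s,2s]$, so if it is closed, its period is at least $s$.
All other closed orbits are Reeb orbits of $\alpha$.
Hence $\rho (\gamma) \ge \min \{ s, \rho (\alpha) \}$, and Theorem~\ref{thm:main} gives $\min \{ u, \rho (\alpha) \} \le E_\alpha (H)$.
This proves (ii).

By Darboux's theorem, the interiors of boxes of size at most $\rho (\alpha)$ cover $M$.
Every set $K$ of sufficiently small diameter lies in one of them, and then $\chat_\alpha (K) \le \rho (\alpha)$ by Lemma~\ref{lem:capacity}.
This proves the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:box}]
The lower bounds follow from Theorem~\ref{thm:subsets}~(ii) and Lemma~\ref{lem:capacity}.
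For small $\epsilon > 0$, the Reeb flow extends the embedding $\iota$ to an embedding of $B^{2n-2} (s) \times [0, 2s + \epsilon]$.
Thus the constant Hamiltonian $H = s + \epsilon$ displaces $Q$, and $E_\alpha (H) = \| H \|_\alpha = s + \epsilon$.

For the last statement, let $R = \sqrt{s / \pi}$ and $0 < \epsilon < s$.
Since $\int_{-R}^R 2 \sqrt{R^2 - y^2} \, dy = s$, there is a smooth function $f$ on $\R$ with $|f| \le s/2 + \epsilon$ and
	\[ 2 \sqrt{R^2 - y^2} < f' (y) \le 3 R \quad \text{for } |y| \le R . \]
The contact flow of $f (y_1)$ moves $x_1$ with velocity $- f' (y_1)$ and $z$ with velocity $f (y_1) - \frac12 y_1 f' (y_1)$, and preserves the other coordinates.
Its time-one map displaces $Q$, and the trajectories starting in $Q$ stay in $\{ |w| \le 4R, \ |z| \le 4s \}$.
If $s$ is small, this set lies in the chart for all $\epsilon$.
Cutting off $f (y_1)$ outside of it gives a Hamiltonian on $M$ with $| H |_\alpha \le s/2 + \epsilon$.
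\end{proof}

\section{Examples on overtwisted manifolds} \label{sec:examples}
We will displace a neighborhood of an incompressible pre-Lagrangian torus, and then pass to covering spaces.
The use of coverings to enlarge capacity while keeping the energy fixed goes back to Lalonde and L.~Polterovich \cite{lp}.
The displacement itself comes from the $h$-principle.

\begin{lem} \label{lem:flexible}
Let $(N,\xi)$ be a closed connected contact manifold with an overtwisted disk $\Delta$, and $K \subset N \setminus \Delta$ a compact set with connected complement.
Suppose a smooth isotopy $\{ f_t \}$ starts at the identity, is the identity near $\Delta$, and satisfies $f_1 (K) \cap K = \emptyset$.
Then the time-one map of some contact isotopy displaces $K$.
\end{lem}

\begin{proof}
All structures in this proof agree with $\xi$ near $\Delta$.
Let $\zeta_t = (f_t)_* \xi$.
For a smooth function $b \colon N \to [0,1]$, let $\zeta_b$ be the almost contact structure that equals $\zeta_{b (x)}$ at each point $x$.
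Fix $b$ with $b = 0$ near $K$ and $b = 1$ near $f_1 (K)$.
Then $\zeta_b$ is contact near $K \cup f_1 (K) \cup \Delta$.
By Theorem~\ref{thm:bem}~(a), there is a path $\tau$ from $\zeta_b$ to a contact structure $\eta$ that is constant near this set.

Define two paths of almost contact structures.
The path $\sigma_1$ runs from $\zeta_1$ to $\zeta_b$ through the structures $\zeta_{b + s (1 - b)}$, and then follows $\tau$ to $\eta$.
It is constant near $f_1 (K)$.
The path $\sigma_2$ follows $\tau$ backwards, and then runs from $\zeta_b$ to $\zeta_0 = \xi$ through the structures $\zeta_{s b}$.
It is constant near $K$.
The loop formed by $\{ \zeta_t \}$, $\sigma_1$ and $\sigma_2$ is contractible, because $\tau$ cancels and the functions $N \to [0,1]$ form a convex set.

Apply Theorem~\ref{thm:bem}~(b) with $A = f_1 (K)$ and with $A = K$.
It allows us to deform $\sigma_1$ and $\sigma_2$, with fixed endpoints, to paths of contact structures that are still constant near $f_1 (K)$ and $K$, respectively.
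We obtain a loop $\{ \xi_t \}$ of contact structures, which by Theorem~\ref{thm:bem}~(b) with $A = \emptyset$ is contractible through contact structures.

Gray's theorem provides isotopies $g_1^t$ and $g_2^t$ that start at the identity, fix $f_1 (K)$ and $K$ pointwise, respectively, and satisfy $(g_1^t)_* \zeta_1 = \sigma_1 (t)$ and $(g_2^t)_* \eta = \sigma_2 (t)$.
Let $\chi_t$ be the concatenation of $f_t$, $g_1^t \circ f_1$ and $g_2^t \circ g_1^1 \circ f_1$, parametrized so that $(\chi_t)_* \xi = \xi_t$.
The set $\chi_1 (K) = g_2^1 (f_1 (K))$ is disjoint from $g_2^1 (K) = K$.

Finally, let $\xi_{s,t}$ be a smooth contraction of the loop, with $\xi_{0,t} = \xi_t$ and $\xi_{1,t} = \xi_{s,0} = \xi_{s,1} = \xi$.
Gray's theorem in the variable $s$ gives diffeomorphisms $G_t$, depending smoothly on $t$, with $(G_t)_* \xi_t = \xi$ and $G_0 = G_1 = \id$.
Then $G_t \circ \chi_t$ is a contact isotopy from the identity to $\chi_1$.
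\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Let $N = (\R / 10 \Z)^{2n-1}$, with coordinates $(p,q,z)$, where $p$ and $q$ have $n-1$ components each.
Let $K_0 = \{ |p_i| \le 1 \text{ for all } i \}$.
If $\varphi$ is a $10$-periodic function that equals the identity near $[-1,1]$, then
	\[ \left( dz + \sum \varphi (p_i) \, dq_i, \ \sum dp_i \wedge dq_i \right) \]
is an almost contact structure on $N$.
By Theorem~\ref{thm:bem}~(a), $N$ has a contact structure that equals $\ker (dz + p \cdot dq)$ near $K_0$.
After a connected sum with an overtwisted sphere, it has an overtwisted disk in the region $\{ 6 < p_1 < 7 \}$.

The complement of $K_0$ is connected.
A smooth isotopy supported in $\{ -2 < p_1 < 5 \}$ translates $K_0$ by $3$ in the $p_1$-direction, and thus displaces it.
By Lemma~\ref{lem:flexible}, some contact isotopy displaces $K_0$.
Extend $dz + p \cdot dq$ from $K_0$ to a contact form on $N$, and multiply it by a constant $\sigma > 0$ so that the resulting form $\alpha_N$ has $\rho (\alpha_N) \ge 1$.
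Let $H$ be the Hamiltonian of the displacing isotopy, and set $C_n = | H |_{\alpha_N}$.
None of these choices depends on $s$.

Lift $\alpha_N$ and the isotopy to the universal cover $\R^{2n-1}$.
The lifted isotopy displaces the preimage of $K_0$, and the maximum of its Hamiltonian at each time is unchanged in absolute value.
The map
	\[ (x,y,z) \mapsto \left( \epsilon x, \ \frac{y}{\epsilon \sigma}, \ \frac{z - \frac12 x \cdot y}{\sigma} \right) \]
pulls back $\sigma (dz + p \cdot dq)$ to $\alpha_0$.
For small $\epsilon$, it embeds $B^{2n-2} (s) \times [0,2s]$ into the preimage of $K_0$.
Thus a box of size $s$ in the universal cover is displaced by a Hamiltonian of norm $C_n$.

For large $j$, the image of this embedding projects injectively to the finite cover $M = (\R / 10 j \Z)^{2n-1}$ of $N$.
The lift of the isotopy to $M$ displaces the resulting box.
Contractible closed Reeb orbits in $M$ project to contractible closed orbits in $N$ of the same period, so the lifted form has $\rho \ge 1$.
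This proves (i).

For (ii), multiply the Hamiltonian on the universal cover by a compactly supported cut-off function that equals $1$ near the trajectories of the box.
Choose a closed ball that contains its support and the image of $B^{2n-2} (s) \times [0,2s]$.
By Theorem~\ref{thm:bem}~(c), a neighborhood of this ball embeds into the given overtwisted manifold $(M,\xi)$.
Extend the contact form from the ball to $M$, and extend the Hamiltonian by zero.
\end{proof}

By Lemma~\ref{lem:capacity}, the boxes in Theorem~\ref{thm:threshold} have $\chat_\alpha = s$, which is arbitrarily large.
This contradicts (\ref{eqn:shelukhin}) as soon as $s > 4 C_n$.
Lemma~\ref{lem:cutoff} with $\gamma = \alpha$ then produces compactly supported Hamiltonians of Hofer length at most $3 C_n$ that displace arbitrarily large balls in $W$.
The symplectic manifold $W$ does not depend on $\alpha$, so for overtwisted $\xi$ it satisfies no inequality of the form (\ref{eqn:symplectic}) with a positive constant.
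We do not identify the step of \cite{lm} that fails in the non-compact case.
The closed case is not affected, and has an independent proof in \cite{usher}.

As a consistency check, Theorems~\ref{thm:subsets}~(i) and \ref{thm:threshold}~(ii) together imply that a closed overtwisted contact manifold is neither strongly fillable nor hypertight.
Both facts are well known, see \cite{bem}.

\section{Open questions} \label{sec:questions}
For boxes of size $s$, Theorem~\ref{thm:subsets}~(ii) gives the lower bound $\min \{ s, \rho (\alpha) \}$.
By Corollary~\ref{cor:box} it is exact when $s \le \rho (\alpha)$.
By Theorem~\ref{thm:threshold}~(i), it cannot be improved by more than the factor $2 C_n$, however large $s$ is.
Our construction does not compute $C_n$.

\begin{que}
Are there arbitrarily large boxes in closed contact manifolds with $\rho (\alpha) = 1$ that can be displaced with energy $E_\alpha$ arbitrarily close to $1$?
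\end{que}

Inequality~(\ref{eqn:sharp}) holds for all contact forms if $\xi$ is strongly fillable or hypertight, and fails for some contact forms if $\xi$ is overtwisted.
We have not determined the exact dividing line.
A related problem for Lagrangians is posed in \cite{sh26}.

\begin{que}
Which of the remaining tight contact structures satisfy inequality~(\ref{eqn:sharp}) for all contact forms and all compact sets?
\end{que}

\end{document}
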